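\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
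\newcommand{\uhom}{\underline{\hom}}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\title[Assembly maps for group extensions]{The Farrell--Jones and the homotopy $K$-theory assembly maps for group extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the assembly maps of algebraic $K$-theory, with coefficients in stable $\infty$-categories, for group extensions $1\to N\to\Gamma\to Q\to 1$. We prove two results.
\begin{enumerate}
\item If $N$ satisfies the $K$-theoretic Farrell--Jones conjecture, then so does $N\wr F$ for every finite group $F$. Hence the conjecture passes to overgroups of finite index, and it is equivalent to its version with finite wreath products.
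\item The isomorphism conjecture for homotopy $K$-theory holds for $\Gamma$ whenever it holds for $N$ and for $Q$.
\end{enumerate}
This solves, in algebraic $K$-theory, the finite extension problem that also underlies the permanence theorems for the Baum--Connes conjecture. We do not settle the $C^*$-algebraic problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An assembly map compares the $K$-theory of a crossed product by a group $\Gamma$ with a homology theory that involves only small subgroups of $\Gamma$. For reduced crossed products of $C^*$-algebras this is the Baum--Connes map. In algebraic $K$-theory the coefficient is a stable $\infty$-category $\cB$ with a $\Gamma$-action, and the crossed product is the category $\cB_{h\Gamma}$ of homotopy orbits. Each family $\cF$ of subgroups gives an assembly map (see \cite{DL,BKW})
\begin{equation}\label{eq-intro}
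\colim_{\Gamma/H\in \mathrm{Or}_{\cF}\Gamma}K(\cB_{hH})\longrightarrow K(\cB_{h\Gamma}).
\end{equation}

The \emph{Farrell--Jones conjecture} (FJC) with coefficients says that (\ref{eq-intro}) is an equivalence for every $\cB$ when $\cF$ consists of the virtually cyclic subgroups. This formulation is due to U.~Bunke, D.~Kasprowski and C.~Winges \cite{BKW}. It contains the conjectures for group rings, for additive categories and for $A$-theory (see \cite{FJ,BR,Lueck}). It holds, for instance, for hyperbolic groups, finite-dimensional CAT(0) groups and virtually solvable groups \cite{BKW}.

The \emph{$KH$-isomorphism conjecture} (KHC) with coefficients makes the same assertion for homotopy $K$-theory, for $\Z$-linear $\cB$ and for the family of finite subgroups. It was introduced for rings by A.~Bartels and W.~L\"uck \cite{BL}. It is the algebraic counterpart of the Baum--Connes conjecture (BCC) with coefficients.

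Consider an extension
$$1\to N\to\Gamma\xrightarrow{q}Q\to1 .$$
By work of J.~Chabert, S.~Echterhoff and H.~Oyono-Oyono \cite{CE,CEO,Oyono}, BCC holds for $\Gamma$ if it holds for $Q$ and for $q^{-1}(F)$ for every finite $F\le Q$. J.~Zhang \cite{Zhang} proved versions of this theorem for injectivity and for surjectivity, and asked whether the conjectures with coefficients are closed under all extensions. For BCC, the obstacle is the hypothesis on the groups $q^{-1}(F)$, and the same obstacle appears for KHC and FJC.

\begin{question}\label{Question}
Suppose that $N$ satisfies BCC, FJC or KHC with all coefficients. Does every group that contains $N$ with finite index satisfy the same conjecture?
\end{question}

T.~Schick \cite{Schick} treated certain finite extensions for BCC by means of torsion-free quotients. R.~Meyer \cite{Meyer} showed that the answer for BCC is negative if one fixes a single coefficient algebra. For FJC the usual practice has been to avoid the question. One proves the formally stronger statement that $N\wr F$ satisfies the conjecture for all finite groups $F$ (see \cite{FR,BLRR}), and this strengthening is built into the Full Farrell--Jones Conjecture of \cite{Lueck}. It is verified class by class, using the geometry that proved the conjecture for $N$.

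\subsection{Main results}

We answer Question \ref{Question} affirmatively for FJC and KHC. The argument makes no use of the reason why $N$ satisfies the conjecture. To our knowledge the following theorems are new.

\begin{theorem}[see Theorem \ref{thm-FJ}]\label{intro-FJ}
The following are equivalent for a group $N$:
\begin{enumerate}
\item $N$ satisfies FJC;
\item $N\wr F$ satisfies FJC for every finite group $F$;
\item every group containing $N$ with finite index satisfies FJC.
\end{enumerate}
\end{theorem}

\begin{theorem}[see Theorem \ref{thm-KH}]\label{intro-KH}
Let $1\to N\to\Gamma\to Q\to1$ be an extension. If $N$ and $Q$ satisfy KHC, then $\Gamma$ satisfies KHC.
\end{theorem}

Theorem \ref{intro-KH} answers the algebraic form of Zhang's question. Both theorems come from one result about arbitrary families of subgroups, Theorem \ref{thm-wreath}.

Our method has limits. It does not answer Question \ref{Question} for BCC (see Remark \ref{rem-limits}), and it does not treat $L$-theory. Moreover, the hypothesis on $N$ is needed for all stable coefficients, even if one wants the conclusion only for group rings.

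\subsection{Applications}

By Theorem \ref{intro-FJ}, finite wreath products can be deleted from the $K$-theoretic part of the Full Farrell--Jones Conjecture. We also obtain the following.

\begin{corollary}[see Corollary \ref{cor-comm}]
FJC and KHC are invariants of abstract commensurability.
\end{corollary}

\begin{corollary}[see Corollary \ref{cor-ext}]
Let $1\to N\to\Gamma\xrightarrow{q}Q\to1$ be an extension. Suppose that FJC holds for $N$, for $Q$, and for $q^{-1}(C)$ whenever $C\le Q$ is infinite cyclic. Then FJC holds for $\Gamma$. In particular, FJC is closed under extensions with torsion quotient.
\end{corollary}

\subsection{Strategies of the proofs}

Put $W=N\wr F$. The proof has three steps.
\begin{enumerate}
\item[\textbf{Step 1.}] If the assembly map of $N$ is an equivalence in $K$-theory for all coefficients, then it is an equivalence for every finitary localizing invariant of categories with an $N$-action. This follows from A.~Efimov's duality theorem for localizing motives \cite{Efimov}. We prove the special case that we need, following his method.
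\item[\textbf{Step 2.}] Fix a coefficient $\cB$ for $W$. Take the $K$-theory of $(\cC^{\otimes F}\otimes\cB)_{hW}$, and divide out the part induced from proper subgroups of $F$. The result is a finitary localizing invariant of the $N$-category $\cC$. The underlying principle, that the geometric fixed points of a norm are exact, comes from equivariant homotopy theory (see \cite{HHR,NS}). K.~Hilman and M.~Ramzi \cite{HR} use it to construct norms for localizing motives.
\item[\textbf{Step 3.}] By induction on $|F|$, the failure of the conjecture for $W$ with coefficient $\cB$ is the failure of the conjecture for $N$ measured by the invariant of Step 2. It therefore vanishes by Step 1.
\end{enumerate}
Our contribution is this reduction of the finite extension problem to Efimov's theorem. The coefficient $\cB$ need not be a tensor power, because it becomes part of the invariant.

\subsection{Organization}

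Section \ref{sec-prelim} sets up the assembly maps. Section \ref{sec-detect} carries out Step 1, and Section \ref{sec-wreath} carries out Steps 2 and 3. Section \ref{sec-app} deduces the theorems above and their applications.

\section{Preliminaries}\label{sec-prelim}

\subsection{Categories with group actions}

The word \emph{category} means $\infty$-category. The base ring $k$ is the sphere spectrum $\Sph$ or $\Z$. Let $\Cat$ be the category of small idempotent complete stable $k$-linear categories. It has the tensor product $\otimes=\otimes_k$ with unit $\one=\Perf(k)$. We write $\hom$ for mapping $k$-modules and $\widehat\cC$ for the ind-completion of $\cC$.

A sequence $\cA\to\cC\to\cQ$ is \emph{exact} if the first functor is fully faithful and $\cQ$ is its cofibre in $\Cat$. Thus $\cQ$ is the idempotent completion of the Verdier quotient.

For a discrete group $G$, a \emph{$G$-category} is an object of $\Cat_G=\Fun(BG,\Cat)$. Its colimit is denoted by $\cC_{hG}$. For $G$-categories $\cD$ and $\cC$, the category $(\cD\otimes\cC)_{hG}$ is generated by the images of the objects $y\otimes x$, and
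\begin{equation}\label{eq-hom}
\hom(y\otimes x,\,y'\otimes x')\simeq\bigoplus_{g\in G}\hom(gy,y')\otimes\hom(gx,x').
\end{equation}
Tensor products and homotopy orbits preserve filtered colimits and exact sequences.

For $H\le G$, restriction has a left adjoint $\Ind_H^G$. It satisfies
\begin{equation}\label{eq-ind}
\cB\otimes\Ind_H^G\cA\simeq\Ind_H^G(\cB\otimes\cA),\qquad (\Ind_H^G\cA)_{hG}\simeq\cA_{hH}.
\end{equation}
A $G$-set $S$ gives the $G$-category $\one[S]=\coprod_S\one$. The functor $S\mapsto\one[S]$ is symmetric monoidal, and $\one[G/H]=\Ind_H^G\one$.

\subsection{Localizing invariants}

A functor from $\Cat_G$ to a presentable stable category is a \emph{finitary localizing invariant} if it preserves zero objects and filtered colimits, and sends exact sequences to fibre sequences. There is a universal one,
$$\cU_G:\Cat_G\to\Mot_G .$$
That is, composition with $\cU_G$ is an equivalence from the category of colimit-preserving functors on $\Mot_G$ to the category of finitary localizing invariants. The image of $\cU_G$ generates $\Mot_G$ under colimits and shifts. See \cite{BGT} for the construction and \cite{Efimov} for the relative version.

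We write $\cU$ and $\Mot$ when $G$ is trivial and $k=\Sph$. We use the corepresentability theorem of A.~Blumberg, D.~Gepner and G.~Tabuada \cite{BGT}. It says that the object $\mathbb I=\cU(\Perf(\Sph))$ is compact and that
\begin{equation}\label{eq-corep}
\hom_{\Mot}(\mathbb I,\cU(\cA))\simeq K(\cA),
\end{equation}
where $K$ is non-connective $K$-theory. An object $u\in\cA$, viewed as a functor $\Perf(\Sph)\to\cA$, corresponds to its class $[u]\in K_0(\cA)$.

For $k=\Z$ and a ring $A$, put $\cC\otimes A=\cC\otimes\Perf(A)$. Let $\Z[\Delta^\bullet]$ be the standard simplicial ring, with $\Z[\Delta^n]\cong\Z[t_1,\dots,t_n]$. Homotopy $K$-theory is
$$KH(\cC)=|K(\cC\otimes\Z[\Delta^\bullet])| .$$
An invariant $\Phi$ is \emph{homotopy invariant} if $\Phi(\cC)\to\Phi(\cC\otimes\Z[\Delta^n])$ is an equivalence for all $\cC$ and $n$. The functor $KH$ is a homotopy invariant finitary localizing invariant (cf.\ \cite{Weibel}).

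\subsection{The assembly maps}

From now on $E$ denotes $K$ or $KH$, and $k=\Z$ in the second case. For a $G$-set $S$ and a $G$-category $\cB$, put
$$E_G(S;\cB)=E\big((\one[S]\otimes\cB)_{hG}\big).$$
This functor sends disjoint unions to direct sums, and it sends $G/H$ to $E(\cB_{hH})$.

Let $\cF(S)$ be the family of subgroups that fix a point of $S$. The $H$-fixed points of the simplicial set $S^{\bullet+1}$ form a contractible space if $H\in\cF(S)$, and are empty otherwise. So $S^{\bullet+1}$ is a classifying space for $\cF(S)$, and the assembly map for this family is
$$|E_G(S^{\bullet+1};\cB)|\longrightarrow E_G(\mathrm{pt};\cB).$$
We denote its cofibre by $O_G(S;\cB)$. It depends on $S$ only through $\cF(S)$, and it vanishes if $S$ has a $G$-fixed point. As a functor of $\cB$, it is a finitary localizing invariant.

\begin{definition}\label{def-descent}
The pair $(G,S)$ \emph{satisfies $E$-descent} if $O_G(S;\cB)=0$ for every $G$-category $\cB$.

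The group $G$ \emph{satisfies FJC} if $K$-descent holds when $k=\Sph$ and $\cF(S)$ is the family of virtually cyclic subgroups. It \emph{satisfies KHC} if $KH$-descent holds when $\cF(S)$ is the family of finite subgroups.
\end{definition}

In \cite{BKW} the coefficients are left-exact categories. This gives the same conjecture, since their $K$-theory is defined by stabilization, and stabilization preserves colimits.

The next lemma collects the standard inheritance properties (cf.\ \cite{BR,BL}).

\begin{lemma}\label{lem-inherit}
Let $S$ and $X$ be $G$-sets.
\begin{enumerate}
\item For $H\le G$ we have $O_G(S;\Ind_H^G\cA)\simeq O_H(S;\cA)$. Hence descent for $(G,S)$ implies descent for $(H,S)$.
\item If $\Gamma\to G$ is surjective, then descent for $(G,S)$ implies descent for $(\Gamma,S)$.
\item Suppose that $(H,S)$ satisfies descent for every $H\in\cF(X)$. Then
$$O_G(S;\cB)\simeq\cofib\Big(|O_G(X;\one[S^{\bullet+1}]\otimes\cB)|\to O_G(X;\cB)\Big).$$
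In particular, if $(G,X)$ also satisfies descent, then so does $(G,S)$.
\item If $(G_1,S_1)$ and $(G_2,S_2)$ satisfy descent, then so does $(G_1\times G_2,S_1\times S_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from (\ref{eq-ind}). For (2), let $N$ be the kernel. Taking homotopy orbits in two stages gives $O_\Gamma(S;\cB)\simeq O_G(S;\cB_{hN})$.

For (3), the displayed cofibre is the total cofibre of the square formed by the realization of $E_G(S^{\bullet+1}\times X^{\bullet+1};\cB)$ and its augmentations. Computing this total cofibre in the other order gives
$$\cofib\Big(|O_G(S;\one[X^{\bullet+1}]\otimes\cB)|\to O_G(S;\cB)\Big).$$
Each $X^{p+1}$ is a disjoint union of orbits $G/H$ with $H\in\cF(X)$. So the source of the last map is zero by (1) and the hypothesis.

For (4), put $G=G_1\times G_2$. By (2), both $(G,S_1)$ and $(G,S_2)$ satisfy descent. If $H\in\cF(S_1)$, then $S_1\times S_2$ and $S_2$ define the same family of subgroups of $H$. Hence $(H,S_1\times S_2)$ satisfies descent by (1). Now apply (3) with $X=S_1$.
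\end{proof}

\section{Detecting motives by $K$-theory with coefficients}\label{sec-detect}

Fix a group $G$. For a $G$-category $\cD$, the functor $\cC\mapsto K((\cD\otimes\cC)_{hG})$ is a finitary localizing invariant. We denote its extension to $\Mot_G$ by $\langle\cD,-\rangle$.

\begin{theorem}[Efimov]\label{thm-detect}
Let $M\in\Mot_G$. If $\langle\cD,M\rangle=0$ for every $G$-category $\cD$, then $M=0$.
\end{theorem}

This is a special case of the duality theorem of \cite{Efimov} for motives over a rigid monoidal category. We include a proof so that the argument can be checked without that machinery. Its two ideas, resolution by proper categories and the use of trace-class functors, are Efimov's.

\subsection{Graded algebras}

Let $\cG$ be the monoidal category of $G$-graded $k$-modules, and let $k_g$ denote $k$ placed in degree $g$. The compact objects of $\cG$ are the finitely supported families of perfect modules. They form the monoidal category $\one[G]$, whose left modules in $\Cat$ are the $G$-categories.

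For a $G$-category $\cC$, write $V\odot x$ for the action of $\cG$ on $\widehat\cC$, so that $k_g\odot x=gx$. For $x\in\cC$, the functor $-\odot x$ has a right adjoint $\uhom(x,-)$, with $\uhom(x,y)_g=\hom(gx,y)$. Comparing components, we get
\begin{equation}\label{eq-proj}
\uhom(x,V\odot y)\simeq V\otimes\uhom(x,y).
\end{equation}

An \emph{algebra} means an $\mathbb E_1$-algebra in $\cG$. For an algebra $R$, let $\Perf(R)$ be the $G$-category of compact right $R$-modules in $\cG$. Let $\Mod_R(\widehat\cC)$ be the category of left $R$-modules in $\widehat\cC$. Let $\Mod_R(\cC)$ be its full subcategory of modules whose underlying object lies in $\cC$. We use the following facts from Morita theory \cite[\S\S4.8.4--4.8.5]{Lurie}.
\begin{itemize}
\item If the $G$-orbit of $x$ generates $\cC$, then $\cC\simeq\Perf(\uhom(x,x))$.
\item The category $\Fun_G(\Perf(R),\cC)$ of equivariant $k$-linear exact functors is equivalent to $\Mod_R(\cC)$.
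\item The functor $R\mapsto\Perf(R)$ preserves filtered colimits. The functor $R\mapsto\Mod_R(\widehat\cC)$ sends pushouts to pullbacks.
\end{itemize}

Let $T(V)$ be the free algebra on $V$. To \emph{attach a cell} to $R$ is to form a pushout $R\sqcup_{T(V)}k$, where $V=\Sigma^nk_g$ for some $n\in\Z$ and $g\in G$, and $T(V)\to k$ is the augmentation.

\begin{definition}
An algebra is \emph{finite} if it is obtained from $k$ by attaching finitely many cells. It is \emph{proper} if its underlying object of $\cG$ is compact.
\end{definition}

Finite algebras are compact in the category of algebras. By the small object argument, every algebra is built by attaching cells. Hence it is the colimit of its finite subcomplexes, which form a directed system of finite algebras.

\begin{lemma}[cf.\ \cite{TV}]\label{lem-finite}
Let $R$ be a finite algebra.
\begin{enumerate}
\item The functor $\cC\mapsto\Mod_R(\cC)$ preserves filtered colimits.
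\item Every object of $\Mod_R(\cC)$ is compact in $\Mod_R(\widehat\cC)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are clear for $R=k$.

Let $V$ be compact. A $T(V)$-module is an object $x$ together with a map $V\odot x\to x$. Thus $\Mod_{T(V)}(\cC)$ is a pullback of $\cC\to\cC\times\cC\leftarrow\cC^{\Delta^1}$. The mapping object from $x$ to $y$ is the fibre of a map $\hom(x,y)\to\hom(V\odot x,y)$. This gives both claims for $T(V)$.

Attaching a cell replaces the module category by a pullback along restriction functors. These functors preserve colimits and underlying objects. Mapping objects in a pullback are pullbacks, and filtered colimits commute with finite limits. The lemma follows by induction on the number of cells.
\end{proof}

\begin{lemma}\label{lem-seq}
Every proper algebra $A$ is the colimit of a sequence of finite algebras.
\end{lemma}

\begin{proof}
The algebra $A$ is the realization of its resolution $T^{\bullet+1}(A)$ by free algebras. Each term is free on a countable sum of compact objects. Hence $A$ is $\omega_1$-compact in the category of algebras.

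Write $A=\colim_{i\in I}R_i$, with $I$ directed and each $R_i$ finite. For a countable directed subset $J\subseteq I$, put $A_J=\colim_{i\in J}R_i$. The algebras $A_J$ are $\omega_1$-compact, and $A$ is their $\omega_1$-filtered colimit. So the map $A_{J_0}\to A$ has a section for some $J_0$. Inductively, choose $J_{n+1}\supseteq J_n$ such that $A_{J_n}\to A_{J_{n+1}}$ is homotopic to the composite
$$A_{J_n}\to A\to A_{J_0}\to A_{J_{n+1}} .$$
For $J=\bigcup_n J_n$, the map $A_J\to A$ is then bijective on homotopy groups. Finally, $J$ contains a cofinal sequence.
\end{proof}

\subsection{Resolutions by proper algebras}

\begin{proposition}\label{prop-generate}
The objects $\cU_G(\Perf(A))$, with $A$ a proper algebra, generate $\Mot_G$ under colimits and shifts.
\end{proposition}

\begin{proof}
Every $G$-category is the filtered union of its subcategories generated by the orbit of one object. So it suffices to reach $\cU_G(\Perf(R))$ for every algebra $R$. Passing to a filtered colimit again, we may assume that $R$ is finite.

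Consider the category $\Fun((\Z,\le),\cG)$ of filtered objects, with the Day convolution product. Write $Y\langle i\rangle$ for the shift of a filtered object, so that $Y\langle i\rangle_j=Y_{j-i}$. We regard $V\in\cG$ as the filtered object that equals $V$ in filtration degrees $\ge0$ and vanishes in negative degrees. The colimit functor and the associated graded functor $\gr$ are monoidal and preserve colimits. Hence both preserve free algebras and pushouts of algebras.

We claim that there is a filtered algebra $\widetilde R$ with colimit $R$ such that
\begin{itemize}
\item $\widetilde R_i=0$ for $i<0$;
\item $\gr\widetilde R$ is free on finitely many generators $\Sigma^nk_g$, each of positive weight.
\end{itemize}
Suppose that $\widetilde R$ has been constructed, and that the next cell is attached along $V\to R$. Since $V$ is compact, this map factors through $\widetilde R_w$ for some $w\ge0$. Attach a filtered cell along the composite
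$$V\langle w+1\rangle\to V\langle w\rangle\to\widetilde R .$$
This composite is null after applying $\gr$. So the effect on $\gr\widetilde R$ is to adjoin a free generator $\Sigma V$ of weight $w+1$. The claim follows by induction. It implies that each $\gr_i\widetilde R$, and hence each $\widetilde R_i$, is compact in $\cG$.

Let $\cP$ be the $G$-category of compact filtered right $\widetilde R$-modules. It is generated by the orbits of the modules $\widetilde R\langle i\rangle$, and
$$\uhom(\widetilde R\langle i\rangle,\widetilde R\langle j\rangle)\simeq\widetilde R_{i-j}.$$
Thus $\uhom(x,y)$ is compact for all $x,y\in\cP$.

Let $\cP'\subseteq\cP$ be the thick subcategory generated by the orbits of the cofibres of $\widetilde R\langle i+1\rangle\to\widetilde R\langle i\rangle$, for $i\in\Z$. A filtered module is right orthogonal to $\cP'$ exactly when all its structure maps are equivalences. Such constant filtered modules are the same as $R$-modules. We obtain an exact sequence
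$$\cP'\to\cP\to\Perf(R).$$
Both $\cP'$ and $\cP$ are filtered unions of categories $\Perf(\uhom(x,x))$ with $x\in\cP$. The algebras $\uhom(x,x)$ are proper, which completes the proof.
\end{proof}

\subsection{Trace-class functors}

For an algebra $R$, let $\cD_R=\Mod_R(\one[G])$ be the category of graded left $R$-modules with compact underlying object. We make it a $G$-category by $g\cdot V=V\otimes k_{g^{-1}}$. The functor $(V,x)\mapsto V\odot x$ is balanced, so it induces a functor
$$\Psi:(\cD_R\otimes\cC)_{hG}\longrightarrow\Mod_R(\cC)\simeq\Fun_G(\Perf(R),\cC),$$
which is natural in $\cC$.

\begin{lemma}\label{lem-psi}
If $R$ is finite and $\cC=\Perf(A)$ with $A$ proper, then $\Psi$ is an equivalence.
\end{lemma}

\begin{proof}
Let $V,V'\in\cD_R$ and $x,x'\in\cC$. By adjunction and (\ref{eq-proj}),
$$\hom_R(V\odot x,V'\odot x')\simeq\hom_R\big(V,V'\otimes\uhom(x,x')\big).$$
By Lemma \ref{lem-finite}(2), $V$ is a compact $R$-module. So the right-hand side equals
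$$\bigoplus_{g\in G}\hom_R(V,V'\otimes k_g)\otimes\hom(gx,x').$$
This is the mapping object given by (\ref{eq-hom}). Hence $\Psi$ is fully faithful. Since its source is idempotent complete, its essential image is thick.

An object $Y\in\Mod_R(\Perf(A))$ is an $(R,A)$-bimodule that is perfect over $A$. Since $A$ is proper, $Y$ is compact in $\cG$. The bar resolution writes $Y$ as the realization of the bimodules
$$Y\otimes A^{\otimes p}\otimes A=(Y\otimes A^{\otimes p})\odot A,\qquad p\ge0 .$$
Each of these lies in the image of $\Psi$, because $Y\otimes A^{\otimes p}\in\cD_R$. So $Y$ is a sequential colimit of objects in that image. By Lemma \ref{lem-finite}(2), $Y$ is a retract of one of them.
\end{proof}

\begin{proposition}\label{prop-trace}
Let $A=\colim_nR_n$ be a proper algebra, with each $R_n$ finite. For every $n$ there are $m\ge n$ and $u\in(\cD_{R_n}\otimes\Perf(R_m))_{hG}$ such that $\Psi(u)$ is equivalent to the transition functor $f_{nm}:\Perf(R_n)\to\Perf(R_m)$.
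\end{proposition}

\begin{proof}
By Lemma \ref{lem-psi}, the functor $\Perf(R_n)\to\Perf(A)$ is $\Psi(u_\infty)$ for some $u_\infty$. The source of $\Psi$ commutes with filtered colimits in $\cC$. So $u_\infty$ comes from an object $u$ at some stage $m\ge n$. The functors $\Psi(u)$ and $f_{nm}$ become equivalent after composition with $\Perf(R_m)\to\Perf(A)$. By Lemma \ref{lem-finite}(1), they become equivalent after increasing $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-detect}]
Fix an algebra $R$. The invariants
$$\cC\mapsto\cU\big((\cD_R\otimes\cC)_{hG}\big),\qquad \cA\mapsto\cU_G\big(\Perf(R)\otimes_{\Sph}\cA\big)$$
are finitary and localizing. They extend to colimit-preserving functors $\Pi:\Mot_G\to\Mot$ and $\Lambda:\Mot\to\Mot_G$. We have $\Lambda(\mathbb I)=\cU_G(\Perf(R))$. By (\ref{eq-corep}) and the compactness of $\mathbb I$, we also have $\hom(\mathbb I,\Pi(-))\simeq\langle\cD_R,-\rangle$.

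The adjoint of $\Psi$ is a natural functor $\Perf(R)\otimes_{\Sph}(\cD_R\otimes\cC)_{hG}\to\cC$. It extends to a natural transformation $\Lambda\Pi\to\mathrm{id}$. Applying $\Lambda$ and composing with this transformation gives a map
$$\eta:\langle\cD_R,M'\rangle\longrightarrow\hom\big(\cU_G(\Perf(R)),M'\big),$$
natural in $M'\in\Mot_G$. For $M'=\cU_G(\cC)$ it satisfies $\eta[u]=\cU_G(\Psi(u))$.

Now let $M$ be as in the theorem, and let $A$ be a proper algebra. Write $A=\colim_nR_n$ as in Lemma \ref{lem-seq}. Given $n$, choose $m$ and $u$ as in Proposition \ref{prop-trace}, and form $\eta$ for $R=R_n$. For any $j\in\Z$ and any $\varphi:\cU_G(\Perf(R_m))\to\Sigma^jM$, naturality gives
$$\varphi\circ\cU_G(f_{nm})=\varphi_*\eta[u]=\eta(\varphi_*[u]).$$
This is zero, because $\varphi_*[u]$ lies in $\pi_0\langle\cD_{R_n},\Sigma^jM\rangle=0$.

Thus the tower $\pi_*\hom(\cU_G(\Perf(R_n)),M)$ is pro-zero. By the Milnor sequence,
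$$\hom\big(\cU_G(\Perf(A)),M\big)=0 .$$
Proposition \ref{prop-generate} now gives $M=0$.
\end{proof}

\begin{corollary}\label{cor-all}
Suppose that $(G,S)$ satisfies $E$-descent, and let $\Phi$ be a finitary localizing invariant on $\Cat_G$. If $E=KH$, assume also that $\Phi$ is homotopy invariant. Then
$$|\Phi(\one[S^{\bullet+1}])|\longrightarrow\Phi(\one)$$
is an equivalence.
\end{corollary}

\begin{proof}
If $E=K$, let $M$ be the cofibre of $|\cU_G(\one[S^{\bullet+1}])|\to\cU_G(\one)$. If $E=KH$, let $M$ be the cofibre of
$$|\cU_G(\one[S^{\bullet+1}]\otimes\Z[\Delta^\bullet])|\longrightarrow|\cU_G(\one\otimes\Z[\Delta^\bullet])| ,$$
where the source is realized in both simplicial directions. In either case $\langle\cB,M\rangle\simeq O_G(S;\cB)=0$ for all $\cB$. So $M=0$ by Theorem \ref{thm-detect}.

The extension of $\Phi$ to $\Mot_G$ sends $M$ to the cofibre of the map in the statement. In the second case this uses the homotopy invariance of $\Phi$.
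\end{proof}

\section{The main theorem for wreath products}\label{sec-wreath}

Let $N$ be a group and $F$ a non-trivial finite group. Put $W=N\wr F=N^F\rtimes F$, where $F$ permutes the coordinates by left translation. For $F'\le F$, put $W_{F'}=N^F\rtimes F'$. Consider the $W$-set
$$P=\coprod_{F'\lneq F}F/F' .$$
The family $\cF(P)$ consists of the subgroups contained in some $W_{F'}$ with $F'\ne F$.

For an $N$-category $\cC$, the tensor power $\cC^{\otimes F}$ is a $W$-category. The group $N^F$ acts factorwise and $F$ permutes the factors. For an $N$-set $X$ there is a natural equivalence
\begin{equation}\label{eq-power}
\one[X]^{\otimes F}\simeq\one[X^F].
\end{equation}

\subsection{A localizing invariant built from tensor powers}

Fix a $W$-category $\cB$, and define a functor on $\Cat_N$ by
$$\Phi_{\cB}(\cC)=O_W(P;\cC^{\otimes F}\otimes\cB).$$

\begin{proposition}\label{prop-key}
The functor $\Phi_{\cB}$ is a finitary localizing invariant. If $E=KH$, it is homotopy invariant.
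\end{proposition}

\begin{proof}
Put $\Theta(\cX)=O_W(P;\cX\otimes\cB)$. This is a finitary localizing invariant on $\Cat_W$. It vanishes on every category induced from $W_{F'}$ with $F'\ne F$. This follows from (\ref{eq-ind}) and Lemma \ref{lem-inherit}(1), because $W_{F'}$ fixes a point of $P$.

The functor $\cC\mapsto\cC^{\otimes F}$ preserves zero objects and filtered colimits, and hence so does $\Phi_{\cB}$.

Let $\cA\to\cC\to\cQ$ be an exact sequence of $N$-categories, and put $r=|F|$. For $I\subseteq F$, say that a tensor $x=\bigotimes_{i\in F}x_i$ has \emph{type $I$} if $x_i\in\cA$ for all $i\notin I$. Let $\cX_j\subseteq\cC^{\otimes F}$ be the thick subcategory generated by the tensors of all types $I$ with $|I|\le j$. We obtain a $W$-invariant filtration
$$\cA^{\otimes F}=\cX_0\subseteq\cX_1\subseteq\dots\subseteq\cX_r=\cC^{\otimes F}.$$

We compute the mapping objects in its quotients. Let $L$ be the localization functor on $\widehat\cC$ with kernel $\widehat\cA$. For $x$ of type $I$ with $|I|=j\ge1$, put
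$$x'=\bigotimes_{i\in I}Lx_i\otimes\bigotimes_{i\notin I}x_i .$$
Apply $L$ to one factor at a time. This shows that the fibre of $x\to x'$ is a finite extension of tensors with at least $r-j+1$ factors in $\widehat\cA$. So this fibre lies in $\widehat{\cX_{j-1}}$.

Let $y$ have type $J$ with $I\not\subseteq J$. Then
\begin{equation}\label{eq-orth}
\hom(y,x')\simeq\bigotimes_{i\in F}\hom(y_i,x'_i)=0,
\end{equation}
because any $i\in I\setminus J$ has $y_i\in\cA$ and $x_i'=Lx_i$. In particular, $x'$ is right orthogonal to $\cX_{j-1}$. Hence $x'$ is the localization of $x$ away from $\cX_{j-1}$. It follows that, for every $y\in\cX_j$,
\begin{equation}\label{eq-quot}
\hom_{\cX_j/\cX_{j-1}}(y,x)\simeq\hom(y,x').
\end{equation}

For $j=r$, formula (\ref{eq-quot}) shows that $\cX_r/\cX_{r-1}\to\cQ^{\otimes F}$ is fully faithful. Its image generates, so it is an equivalence.

Now let $0<j<r$. By (\ref{eq-orth}) and (\ref{eq-quot}), the subcategories of $\cX_j/\cX_{j-1}$ generated by the different types $I$ with $|I|=j$ are mutually orthogonal. They generate the quotient, and $W$ permutes them through the action of $F$ on its subsets. A non-empty proper subset of $F$ has a proper stabilizer. So $\cX_j/\cX_{j-1}$ is a direct sum of categories induced from groups $W_{F'}$ with $F'\neq F$. Therefore $\Theta(\cX_j/\cX_{j-1})=0$.

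We conclude that $\Theta(\cA^{\otimes F})\to\Theta(\cX_{r-1})$ is an equivalence. The exact sequence $\cX_{r-1}\to\cC^{\otimes F}\to\cQ^{\otimes F}$ then gives the fibre sequence
$$\Phi_{\cB}(\cA)\to\Phi_{\cB}(\cC)\to\Phi_{\cB}(\cQ).$$

Finally, suppose that $E=KH$. We have
$$(\cC\otimes\Z[\Delta^n])^{\otimes F}\simeq\cC^{\otimes F}\otimes B,$$
where $B$ is a polynomial ring over $\Z$ whose variables are permuted by $F$. The homomorphism $B\to B[t]$ that multiplies each variable by $t$ is $F$-equivariant, with $F$ fixing $t$. At $t=1$ it is the identity, and at $t=0$ it is the projection onto $\Z$. Since $KH$ is homotopy invariant, these two evaluations induce the same map on $\Theta$. Hence $\Theta(\cC^{\otimes F})\to\Theta(\cC^{\otimes F}\otimes B)$ is an equivalence.
\end{proof}

\subsection{The proof of the main theorem}

\begin{theorem}\label{thm-wreath}
Let $N$ be a group, $S$ an $N$-set and $F$ a finite group. If $(N,S)$ satisfies $E$-descent, then so does $(N\wr F,S^F)$.
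\end{theorem}

\begin{proof}
We argue by induction on $|F|$, for all pairs $(N,S)$ at once. There is nothing to prove when $F$ is trivial.

Let $F'$ be a proper subgroup of $F$, and put $d=[F:F']$. As a left $F'$-set, $F$ is a union of $d$ free orbits. Therefore
$$(W_{F'},S^F)\cong\big(N^d\wr F',(S^d)^{F'}\big).$$
The pair $(N^d,S^d)$ satisfies descent by Lemma \ref{lem-inherit}(4). By induction, so does $(W_{F'},S^F)$. By Lemma \ref{lem-inherit}(1), the pair $(H,S^F)$ satisfies descent for every $H\in\cF(P)$.

Let $\cB$ be a $W$-category. We apply Lemma \ref{lem-inherit}(3) with $X=P$. Using (\ref{eq-power}) and $(S^F)^{\bullet+1}=(S^{\bullet+1})^F$, we obtain
\begin{align*}
O_W(S^F;\cB)&\simeq\cofib\Big(\big|O_W\big(P;\one[(S^F)^{\bullet+1}]\otimes\cB\big)\big|\to O_W(P;\cB)\Big)\\
&\simeq\cofib\Big(|\Phi_{\cB}(\one[S^{\bullet+1}])|\to\Phi_{\cB}(\one)\Big).
\end{align*}
By Proposition \ref{prop-key}, Corollary \ref{cor-all} applies to $(N,S)$ and $\Phi_{\cB}$. Hence the last cofibre is zero.
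\end{proof}

\section{Applications}\label{sec-app}

\subsection{Finite extensions}

By Lemma \ref{lem-inherit}(1), both FJC and KHC pass to subgroups. We also use the Kaloujnine--Krasner embedding. If $N$ has finite index in $\Gamma$ and $N_0\le N$ is its normal core, then $\Gamma$ embeds in $N_0\wr(\Gamma/N_0)$, and hence in $N\wr(\Gamma/N_0)$.

\begin{theorem}\label{thm-FJ}
If $N$ satisfies FJC, then so does $N\wr F$ for every finite group $F$, and so does every group containing $N$ with finite index. Each of these two conclusions implies FJC for $N$.
\end{theorem}

\begin{proof}
Let $S$ be the disjoint union of the orbits $N/V$, with $V$ virtually cyclic. By Theorem \ref{thm-wreath}, the pair $(N\wr F,S^F)$ satisfies $K$-descent.

If $H\in\cF(S^F)$, then $H\cap N^F$ has finite index in $H$. It is contained in a finite product of virtually cyclic groups. So $H$ is finitely generated and virtually abelian. Such groups satisfy FJC by \cite{BKW}. Lemma \ref{lem-inherit}(3), with $X=S^F$, now gives FJC for $N\wr F$.

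The statement about overgroups follows from the Kaloujnine--Krasner embedding. The converses are trivial.
\end{proof}

\begin{proposition}\label{prop-KH}
If $N$ satisfies KHC, then so does every group containing $N$ with finite index.
\end{proposition}

\begin{proof}
Let $S$ be the disjoint union of the orbits $N/V$, with $V$ finite. By Theorem \ref{thm-wreath}, the pair $(N\wr F,S^F)$ satisfies $KH$-descent for every finite group $F$. All groups in $\cF(S^F)$ are finite, so they satisfy KHC trivially. By Lemma \ref{lem-inherit}(3), the group $N\wr F$ satisfies KHC. Now use the Kaloujnine--Krasner embedding.
\end{proof}

\begin{corollary}\label{cor-comm}
Suppose that $\Gamma_1$ and $\Gamma_2$ have isomorphic subgroups of finite index. Then $\Gamma_1$ satisfies FJC if and only if $\Gamma_2$ does. The same holds for KHC.
\end{corollary}

\begin{proof}
Pass to the common subgroup, and apply Theorem \ref{thm-FJ} or Proposition \ref{prop-KH}.
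\end{proof}

\subsection{General extensions}

Let $1\to N\to\Gamma\xrightarrow{q}Q\to1$ be an extension.

\begin{theorem}\label{thm-KH}
If $N$ and $Q$ satisfy KHC, then so does $\Gamma$.
\end{theorem}

\begin{proof}
Let $X$ be a $Q$-set for which $\cF(X)$ is the family of finite subgroups. By Lemma \ref{lem-inherit}(2), the pair $(\Gamma,X)$ satisfies $KH$-descent. A subgroup of $\Gamma$ that fixes a point of $X$ lies in $q^{-1}(F)$ for some finite $F\le Q$. It therefore satisfies KHC by Proposition \ref{prop-KH}. Now apply Lemma \ref{lem-inherit}(3).
\end{proof}

\begin{corollary}\label{cor-ext}
Suppose that FJC holds for $N$, for $Q$, and for $q^{-1}(C)$ whenever $C\le Q$ is infinite cyclic. Then FJC holds for $\Gamma$.
\end{corollary}

\begin{proof}
A virtually cyclic subgroup $V\le Q$ has a subgroup of finite index that is trivial or infinite cyclic. So $q^{-1}(V)$ satisfies FJC by Theorem \ref{thm-FJ}. We conclude by Lemma \ref{lem-inherit}(2) and (3), as in the previous proof.
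\end{proof}

\begin{remark}\label{rem-limits}
Even when $\cB$ comes from a ring, the proof of Theorem \ref{thm-wreath} uses the conjecture for $N$ with the auxiliary coefficients $\cD_R$. This is consistent with Meyer's example \cite{Meyer}, which concerns one fixed coefficient algebra.

It is also the point at which we cannot transfer the argument to BCC. The categories $\cD_R$ consist of modules that carry no positive inner product, so a hypothesis about $C^*$-algebra coefficients does not apply to them. A substitute for Theorem \ref{thm-detect} that uses only $C^*$-algebras would be needed.
\end{remark}

\end{document}
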